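\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\tO}{\tilde O}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\E}{\mathbb{E}}

\title{Minimum $p$-Union with Paths and with Colors:\\ Steiner $k$-Forest, Dial-a-Ride and Min-Rep}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smallest $p$-Edge Subgraph (S$p$ES), the minimization form of Densest $k$-Subgraph, has an $O(n^{3-2\sqrt2+\epsilon})\approx n^{0.172}$ approximation, which is conjectured to be optimal. For its classical generalizations, the known ratios have remained much larger.

We improve the ratios for two of them. For Steiner $k$-Forest with arbitrary edge lengths we give an $\tO(n^{1/4})$-approximation, where the previous bound, from 2007, was $\tO(\sqrt n)$. The same improvement follows for the Dial-a-Ride problem. For Min-Rep we give an $O(n^{1/5}\log^2 n)$-approximation, where the previous bound, from 2009, was $\tO(n^{1/3})$. The second result holds for the more general problem of spanning $p$ colors of an edge-colored graph with as few vertices as possible. Both algorithms are combinatorial and run in randomized polynomial time.
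\end{abstract}

\section{Introduction}

The \emph{Densest $k$-Subgraph} problem (D$k$S) asks for $k$ vertices of a graph that span as many edges as possible. The \emph{Smallest $p$-Edge Subgraph} problem (S$p$ES) asks for the fewest vertices that span $p$ edges. The best known ratios are $O(n^{1/4+\epsilon})$ for D$k$S~\cite{BCCFV} and $O(n^{3-2\sqrt2+\epsilon})$ for S$p$ES~\cite{CDK}. Both are optimal if dense subgraphs planted in random graphs are as hard to detect as conjectured in~\cite{CDK}.

Much of the interest in these two problems comes from the problems that contain them. Chlamt\'a\v{c}, Dinitz, Konrad, Kortsarz and Rabanca~\cite{CDKKR} asked how much harder they become when edges are replaced by hyperedges. They studied \emph{Minimum $p$-Union} (M$p$U), in which one chooses $p$ out of $m$ hyperedges so that their union is small. They gave an $O(\sqrt m)$-approximation, later improved to $O(m^{1/4+\epsilon})$~\cite{CDM}, and showed that the problem is solvable exactly when the hyperedges are intervals of a line.

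Their main example of a problem that inherits the hardness of S$p$ES is \emph{Steiner $k$-Forest}: connect $k$ of a given list of vertex pairs as cheaply as possible. On a tree this is M$p$U with paths as hyperedges, one step beyond intervals. General graphs reduce to trees with a logarithmic loss. Since there can be $n^2$ paths, however, the $m^{1/4+\epsilon}$ bound gives nothing better than $\sqrt n$. That is also the ratio obtained by Gupta, Hajiaghayi, Nagarajan and Ravi~\cite{GHNR}, and to our knowledge it has not been improved for general edge lengths.

A second generalization keeps the graph but changes what is counted. The edges are colored, and only distinct colors count. Its best-known special case is \emph{Min-Rep}~\cite{Kor}, a minimization form of Label Cover from which many hardness results in network design are derived. Here the best known ratio is $\tO(n^{1/3})$~\cite{CHK}.

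The two problems share an obstacle. Algorithms for S$p$ES may stop at any small dense subgraph that they meet. In Steiner $k$-Forest such a subgraph may be expensive to connect, and in Min-Rep it may carry very few colors. How close to the ratio for S$p$ES can one come in spite of this?

\subsection{Our Results}

Let $n$ be the number of vertices, and for Steiner $k$-Forest let $q$ be the number of demand pairs, counted with repetition. The notation $\tO$ hides factors polylogarithmic in $n$ and $q$. All our algorithms run in randomized polynomial time. We first halve the exponent for Steiner $k$-Forest.

\begin{theorem}\label{thm:forest}
Steiner $k$-Forest with arbitrary nonnegative edge lengths has an $O(n^{1/4}\log^6(nq))$-approximation.
\end{theorem}

In the \emph{Dial-a-Ride} problem, a vehicle of limited capacity must carry objects from their sources to their destinations in an $n$-point metric. It may not drop an object on the way, and its tour should be as short as possible. Gupta et al.~\cite{GHNR} proved that an $\alpha$-approximation for Steiner $k$-Forest yields an $O(\alpha\log^2 n)$-approximation for Dial-a-Ride. So their $\tO(\sqrt n)$ bound for this problem improves as well.

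\begin{corollary}
Dial-a-Ride has an $\tO(n^{1/4})$-approximation, for every vehicle capacity.
\end{corollary}

For the colored problem, which we call \emph{Smallest $p$-Color Subgraph}, we get a smaller exponent.

\begin{theorem}\label{thm:color}
Smallest $p$-Color Subgraph, and in particular Min-Rep, has an $O(n^{1/5}\log^2 n)$-approximation.
\end{theorem}

We do not claim that the exponents $1/4$ and $1/5$ are optimal. Steiner $k$-Forest and Smallest $p$-Color Subgraph both contain S$p$ES, so under the conjecture of~\cite{CDK} neither exponent can fall below $3-2\sqrt2\approx0.172$. The distance to this bound shrinks from $0.33$ to $0.08$ for the first problem, and from $0.16$ to $0.03$ for the second.

\subsection{Related Work}

Hajiaghayi and Jain~\cite{HJ} related Steiner $k$-Forest to D$k$S. Segev and Segev~\cite{SS} gave an $\tO(\min\{n^{2/3},\sqrt q\})$-approximation, and Gupta et al.~\cite{GHNR} improved it to $\tO(\min\{\sqrt n,\sqrt k\})$. For unit or nearly uniform lengths, Dinitz, Kortsarz and Nutov~\cite{DKN} obtained roughly $n^{0.448}$, using the algorithm for S$p$ES as a subroutine. Theorem~\ref{thm:forest} improves this case too. For Dial-a-Ride with capacity $c$, Charikar and Raghavachari~\cite{CR} gave an $\tO(\sqrt c)$-approximation. The bounds in terms of $k$ and $c$ remain better than ours when these parameters are below $\sqrt n$.

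The $O(n^{1/3}\log^{2/3}n)$-approximation for Min-Rep is due to Charikar, Hajiaghayi and Karloff~\cite{CHK}. Spanning all colors of an arbitrary edge coloring is known as Minimum Rainbow Subgraph, for which Tirodkar and Vishwanathan~\cite{TV} gave a ratio of $\tO(n^{1/3})$. Maximization versions of Label Cover are treated in~\cite{CMMV}.

We build on several known ideas. The algorithm in Section~\ref{sec:cheap} adapts the greedy and two-step neighborhood procedures of Feige, Kortsarz and Peleg~\cite{FKP}. Treating a demand pair as a point of a product space appears in~\cite{GHNR}. Combining random sampling with greedy steps for Min-Rep appears in~\cite{CHK}, and following the growth of the optimum through guessed neighborhoods is the method of~\cite{BCCFV,CDK}. The new ingredients are the bundling of demand pairs in Section~\ref{sec:forest} and the degree reduction for colored graphs in Section~\ref{sec:color}.

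\subsection{Organization}

Section~\ref{sec:prelim} contains the definitions and two standard tools. Section~\ref{sec:cheap} solves a dense subgraph problem in which a cost constraint replaces the cardinality constraint. Section~\ref{sec:forest} reduces Steiner $k$-Forest to that problem and proves Theorem~\ref{thm:forest}. Section~\ref{sec:color}, which is independent of these two sections, proves Theorem~\ref{thm:color}. Open problems are in Section~\ref{sec:open}.

\section{Preliminaries and Notation}\label{sec:prelim}

Logarithms are in base 2, and $L=\lfloor\log n\rfloor+1$. We write $\Gamma_G(Y)$ for the set of neighbors of $Y$ in $G$, and $e(A,B)$ for the number of edges between $A$ and $B$. A set of colored edges is \emph{rainbow} if its colors are distinct. A vertex set \emph{spans} the colors of the edges it induces.

\begin{definition}
In \emph{Steiner $k$-Forest} we are given an undirected graph with nonnegative edge lengths, a list of $q$ vertex pairs (repetitions allowed), and an integer $k\le q$. The goal is a subgraph of minimum total length that connects at least $k$ of the pairs.
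\end{definition}

\begin{definition}
In \emph{Smallest $p$-Color Subgraph} we are given a simple graph with a color on each edge, and an integer $p$. The goal is a smallest vertex set that spans at least $p$ colors. \emph{Min-Rep} is the case in which the graph is bipartite, each side is partitioned into groups, the color of an edge is the pair of groups it joins, and all colors must be spanned.
\end{definition}

\subsection{Relationship Between Problems}

\begin{observation}
S$p$ES is a special case of both problems.
\end{observation}

For the colored problem, give every edge its own color. For Steiner $k$-Forest, take a star with unit lengths whose leaves are the vertices, and make every edge a demand pair~\cite{CDKKR}.

As with M$p$U~\cite{CDKKR}, it is enough to make partial progress at a good price. In the next lemma a \emph{unit} is a demand pair or a color.

\begin{lemma}\label{lem:greedy}
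Suppose that $p$ units must be covered. Suppose that whenever $r\ge1$ units are still missing, we can list polynomially many partial solutions, one of which covers $x\ge1$ new units at cost at most $\rho\cdot\OPT\cdot\min\{x,r\}/r$. Then we can find a solution of cost at most $\rho(1+\ln p)\OPT$.
\end{lemma}
\begin{proof}
Repeatedly add the listed solution that minimizes cost divided by $\min\{x,r\}$. If $y=\min\{x,r\}$, then $y/r\le\frac1r+\frac1{r-1}+\dots+\frac1{r-y+1}$. The total cost is therefore at most $\rho\cdot\OPT\cdot\sum_{i=1}^p1/i$.
\end{proof}

Because the lemma works with a list, we may guess any parameter that has polynomially many possible values.

Call a rooted tree \emph{dyadic} if its leaves are all at level $0$ and every edge between levels $i$ and $i+1$ has length $2^i$.

\begin{theorem}[Fakcharoenphol, Rao and Talwar~\cite{FRT}]\label{thm:frt}
Given an $n$-point metric, after rescaling it one can sample in polynomial time a dyadic tree whose leaves are the points, such that no distance decreases and every distance increases by a factor of $O(\log n)$ in expectation.
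\end{theorem}

\section{Dense Subgraphs on Cheap Vertex Sets}\label{sec:cheap}

In this section $G=(A,B,E)$ is a simple bipartite graph with $|A|,|B|\le n$. Each side has a family of \emph{cheap} sets, closed under taking subsets. We assume a subroutine that, given polynomially bounded nonnegative integer weights on one side, returns a cheap set of maximum weight. In particular, for any fixed set on one side we can find the cheap set on the other side that has the most edges to it. We call this set the \emph{best response}.

\begin{lemma}\label{lem:cheap}
Let $j,k>0$, and suppose there are cheap sets $A^*\subseteq A$ and $B^*\subseteq B$ with $|A^*|\le j$ and $e(A^*,B^*)\ge k$. Let $\gamma$ be an integer with $\gamma^3\ge2^{10}Lnj/k$. Then, for some $a\in\{1,\gamma\}$, we can find sets $A'\subseteq A$ and $B'\subseteq B$, each a union of at most $a$ cheap sets, with
\[
e(A',B')\ge\frac{ak}{4L\gamma}.
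\]
\end{lemma}

So the ratio is $\tO((n/d)^{1/3})$, where $d=k/j$ is the degree of the hidden solution. The idea is that $\gamma$ cheap sets on each side contain $\gamma^2$ pairs of cheap sets. If buying them does not give enough edges, then the vertices of $A^*$ have low degree in $G$, and the neighborhood of one of them is rich in vertices of $B^*$.

\paragraph{Algorithm 1.} Let $k_1=k/L$. For each $D\in\{1,2,4,\dots,2^{L-1}\}$, start from $G$ and do the following.
\begin{enumerate}
\item While the ungrouped part of $B$ contains a cheap set of size at least $k_1/(4D)$, make that set a \emph{group}. Then delete the ungrouped vertices of $B$. From now on, degrees and neighborhoods refer to the remaining graph.
\item Repeat $\gamma$ times: among the vertices of $A$ not yet selected, select a cheap set of maximum total degree. Let $A_0$ be the union of these sets. List two candidates: $A_0$ with its best response, and $A_0$ with the $\gamma$ groups that have the most edges to it (or all groups, if there are fewer).
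\item For each $v\in A$, partition $\Gamma(v)$ by repeatedly removing a largest cheap subset. List each part with its best response.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:cheap}]
Classify the vertices of $B^*$ by their number of neighbors in $A^*$. For one of the $L$ values of $D$, the vertices for which this number is in $[D,2D)$ have at least $k_1$ edges to $A^*$ in total. Consider this iteration.

The ungrouped vertices of the class form a cheap set. So there are fewer than $k_1/(4D)$ of them, and they have fewer than $k_1/2$ edges to $A^*$. Let $B_1$ be the set of grouped vertices of the class. Then $B_1$ is cheap, $e(A^*,B_1)\ge k_1/2$, and each vertex of $B_1$ has at least $D$ neighbors in $A^*$. The number of groups is $N\le4Dn/k_1$.

Let $A_1=A^*\setminus A_0$, and let $\omega$ be its total degree. The cheap set $A_1$ was available in every round of Step~2, so $A_0$ has total degree at least $\gamma\omega$. The two candidates of Step~2 therefore have at least
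\[
e(A_0,B_1)\qquad\text{and}\qquad\gamma\omega\cdot\min\{1,\gamma/N\}
\]
edges, respectively. If either has $k_1/4$ edges, we are done with $a=\gamma$. Assume that neither does. The first bound gives $e(A_1,B_1)>k_1/4$, and hence $\omega>k_1/4$. The second bound then forces $\gamma<N$ and
\begin{equation}\label{eq:omega}
\omega<\frac{Nk_1}{4\gamma^2}\le\frac{Dn}{\gamma^2}.
\end{equation}

For $v\in A_1$, let $d_v$ be its number of neighbors in $B_1$. The vertices with $d_v<k_1/(16j)$ contribute at most $k_1/16$ to $\sum_vd_v$. So do the vertices with $d_v<k_1\deg(v)/(16\omega)$. Since $\sum_vd_v>k_1/4$, some $v\in A_1$ satisfies
\[
d_v\ge\frac{k_1}{16j}\qquad\text{and}\qquad\frac{d_v}{\deg(v)}\ge\frac{k_1}{16\omega}.
\]

Consider the partition of $\Gamma(v)$ in Step~3. As long as at least $d_v/2$ vertices of $\Gamma(v)\cap B_1$ remain, the next part has size at least $d_v/2$. Thus at most $2\deg(v)/d_v$ parts suffice to cover half of $\Gamma(v)\cap B_1$, and one part $P$ has
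\[
|P\cap B_1|\ge\frac{d_v^2}{4\deg(v)}\ge\frac{k_1^2}{2^{10}j\omega}.
\]
The best response to $P$ has at least $e(A^*,P)\ge D\,|P\cap B_1|$ edges to it. By~\eqref{eq:omega} and the choice of $\gamma$, this is at least
\[
\frac{k_1^2\gamma^2}{2^{10}jn}\ge\frac{k_1}{\gamma},
\]
and we are done with $a=1$.
\end{proof}

\section{Steiner $k$-Forest}\label{sec:forest}

\subsection{Overview of our Algorithm}

Suppose that we aim for ratio $g$, and that the optimum connects $k$ pairs at cost $\tau$. Then we can afford to pay $\lambda=g\tau/k$ per pair. Lemma~\ref{lem:cheap} is weak when the optimum has low degree, for example when the demand pairs form a matching. We show that the degree can always be raised to about $g$.

To do so we sweep the tree from the leaves upward. Pairs whose first endpoints have merged, and whose second endpoints have also merged, travel together. They keep moving up as long as their combined budget pays for the next edge. When it does not, they stop and become a single edge of an auxiliary graph. A set that stops at an edge length of $2^i$ has fewer than $2^i/\lambda$ pairs, while the optimum contains only $O(\tau/2^i)$ nodes of that level. So the optimum has degree about $k\lambda/\tau=g$ in the auxiliary graph. Lemma~\ref{lem:cheap} now gives ratio about $(n/g)^{1/3}$, which equals $g$ for $g=n^{1/4}$.

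Throughout this section, $g=n^{1/4}$ and $\ell=\log(4nq)$. A \emph{rooted subtree} is a connected subtree that contains the root. It \emph{contains} a pair if it contains both endpoints. The main step is the following.

\begin{lemma}\label{lem:rooted}
Let $T$ be a dyadic tree with at most $n$ leaves and at most $q$ pairs of distinct leaves. Suppose we are given $\tau$ and $k\ge1$ such that some rooted subtree $R^*$ of length at most $\tau$ contains at least $k$ pairs. Then in polynomial time we can find a rooted subtree $R$ that contains $x\ge1$ pairs and satisfies
\[
\len(R)=O(g\ell^4)\cdot\frac{\tau}{k}\cdot\min\{x,k\}.
\]
\end{lemma}

Let $\lambda=g\tau/k$, and let $h\ge1$ be the level of the root. Since $R^*$ contains an edge at the root, $2^h\le2\tau$. The number of levels $i\le h$ with $2^i>\lambda$ is therefore at most $\log k+2\le\ell$.

\subsection{Bundling the Demand Pairs}

Order the two endpoints of each pair arbitrarily. A \emph{cell} of level $i$ is an ordered pair $(u,v)$ of level-$i$ nodes, possibly equal. A demand pair $(s,t)$ lies in this cell if $s$ is a descendant of $u$ and $t$ is a descendant of $v$. Each cell below the top level is contained in one cell of the next level.

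\paragraph{Algorithm 2.} Initially all pairs are \emph{active}. For $i=0,1,\dots,h$, and for each cell of level $i$, let $P$ be the set of active pairs in the cell. If $0<|P|<2^i/\lambda$, declare $P$ a \emph{bundle} of level $i$ and make its pairs inactive. The pairs that are still active at the end form the \emph{residue}.

\begin{lemma}\label{lem:bundle}
\begin{enumerate}
\item[(a)] Let $P$ be a bundle in the cell $(u,v)$. The paths that join the first endpoints of $P$ to $u$, and the second endpoints to $v$, have a union of length at most $4\ell\lambda|P|$.
\item[(b)] If the residue is nonempty, we can find a rooted subtree as in Lemma~\ref{lem:rooted}.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $P$ have level $i$, and consider a cell of level $i'<i$ that meets $P$. No bundle was formed in this cell, so it had at least $2^{i'}/\lambda$ active pairs in round $i'$. These pairs share a cell at every higher level, so they become inactive together. Hence all of them belong to $P$. It follows that at most $|P|\min\{1,\lambda/2^{i'}\}$ cells of level $i'$ meet $P$. Each such cell accounts for at most two edges of length $2^{i'}$. The total length is at most
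\[
2|P|\sum_{i'<i}\min\{2^{i'},\lambda\}\le2|P|(2\lambda+\ell\lambda)\le4\ell\lambda|P|.
\]

(b) A nonempty residue $P$ has $|P|\ge2^h/\lambda$. Order it so that the pairs of every cell are consecutive, take the first $x=\min\{|P|,k\}$ pairs, and join their endpoints to the root. At each level, at most one cell is taken only in part. The fully taken cells are counted as in (a), so the length is at most $4\ell\lambda x+2^{h+1}$. If $x=|P|$ then $2^h\le\lambda x$, and if $x=k$ then $2^h\le2\tau\le2\lambda x$. The length is thus $O(\ell\lambda x)$, as required.
\end{proof}

\subsection{An $\tO(n^{1/4})$-approximation}

\begin{proof}[Proof of Lemma~\ref{lem:rooted}]
By Lemma~\ref{lem:bundle}(b) we may assume that the bundles partition the pairs. Say that a bundle has \emph{type} $(i,M)$, where $M$ is a power of two, if its level is $i$ and its size is in $[M,2M)$. Every type that occurs satisfies
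\begin{equation}\label{eq:M}
1\le M<2^i/\lambda,
\end{equation}
so there are at most $\ell^2$ types. We guess a type whose bundles include at least $k/\ell^2$ of the pairs contained in $R^*$. At least $k_0=k/(2\ell^2M)$ bundles of this type include such a pair.

Build a bipartite graph $G$ whose two sides are copies of the set of level-$i$ nodes. Join $u$ on the left to $v$ on the right if the cell $(u,v)$ holds a bundle of type $(i,M)$. A cell holds at most one bundle, so $G$ is simple. Call a set of nodes cheap if the union of their paths to the root has length at most $\tau$. The subroutine required in Section~\ref{sec:cheap} is the standard dynamic program for knapsack on a tree. For each node and each total weight, it records the least length that collects this weight below the node.

Let $A^*$ and $B^*$ both be the set of level-$i$ nodes of $R^*$. These sets are cheap, and $e(A^*,B^*)\ge k_0$. Their size is at most $j=2\tau/2^i$. Indeed, for $i<h$ each of these nodes has its own parent edge of length $2^i$, and for $i=h$ there is one node and $2^h\le2\tau$. By~\eqref{eq:M},
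\[
\frac{j}{k_0}=\frac{4\ell^2M\tau}{2^ik}<\frac{4\ell^2\tau}{\lambda k}=\frac{4\ell^2}{g}.
\]
Since $n=g^4$ and $L\le\ell$, the integer $\gamma=\lceil16\ell g\rceil$ satisfies $\gamma^3\ge2^{10}Lnj/k_0$.

Apply Lemma~\ref{lem:cheap} with $k_0$ in place of $k$, and let $a,A',B'$ be the result. Choose $f=\min\{e(A',B'),\lceil k_0\rceil\}$ of the edges between $A'$ and $B'$. As $a\le\gamma$, we have $f\ge ak_0/(4L\gamma)$. Let $x_0$ be the number of pairs in the $f$ corresponding bundles. Then
\[
x_0\ge fM\ge\frac{ak}{8L\ell^2\gamma}
\qquad\text{and}\qquad
x_0<2M(k_0+1)\le5k,
\]
where the last step uses $M<2^h/\lambda\le2k$.

Let $R$ consist of the paths from $A'\cup B'$ to the root, together with the paths of Lemma~\ref{lem:bundle}(a) for the chosen bundles. This rooted subtree contains $x\ge x_0$ pairs, and
\[
\len(R)\le2a\tau+4\ell\lambda x_0\le\bigl(16L\ell^2\gamma+4\ell g\bigr)\frac{\tau x_0}{k}=O(g\ell^4)\,\frac{\tau x_0}{k}.
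\]
Finally, $x_0\le5\min\{x,k\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
Contract all edges of length zero and count the pairs that this connects. If the graph is disconnected, join its components by sufficiently long edges. Apply Theorem~\ref{thm:frt} to the shortest-path metric, and let $\OPT_T$ be the optimum in the resulting tree $T$. Mapping each edge of an optimal solution to its path in $T$ shows that $\E[\OPT_T]=O(\log n)\OPT$. Conversely, a depth-first traversal of a connected subtree $R$ of $T$ connects the points in $R$, in the original graph, at cost at most $2\,\len(R)$. It therefore suffices to approximate $\OPT_T$ by a collection of connected subtrees.

We use Lemma~\ref{lem:greedy}. Suppose that $r$ pairs are still missing, and discard the pairs already covered. The optimum in $T$ connects at least $r$ of the remaining pairs. Fix exactly $r$ of them. Some component of the optimum contains $\kappa\ge1$ of these pairs and has length at most $\kappa\cdot\OPT_T/r$. Guess $\kappa$, the highest node of this component, and its length $\tau$ rounded up to a power of two. Apply Lemma~\ref{lem:rooted} below that node, with $\kappa$ in place of $k$. We obtain $x\ge1$ new pairs at cost
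\[
O(g\ell^4)\cdot\frac{\tau}{\kappa}\cdot\min\{x,\kappa\}\le O(g\ell^4)\cdot\OPT_T\cdot\frac{\min\{x,r\}}{r}.
\]
Lemma~\ref{lem:greedy} and the embedding each lose a further factor of $O(\ell)$. The expected ratio is $O(g\ell^6)$, and the best of several independent runs achieves this ratio with high probability.
\end{proof}

\section{Min-Rep and Smallest $p$-Color Subgraph}\label{sec:color}

For S$p$ES, a vertex set with many edges is already progress, so one may assume that all degrees are small. With colors this fails, since the edges may all have the same color. We first show that the degrees can still be reduced, by deleting edges in a way that spares most of the optimum. We then use this reduction on the whole graph, and again inside two neighborhoods of a guessed vertex.

\subsection{Reducing the Degrees}

The procedure below is given a colored simple bipartite graph with sides $U$ and $W$, each of size at most $n$, an integer $\sigma\ge1$, and a real $t\ge1$. A \emph{sample} of a set $X$ is a uniformly random subset of size $\min\{\sigma,|X|\}$. To \emph{complete} a sample, add $\sigma$ vertices of the opposite side by the greedy algorithm for maximum coverage. The result spans at least half as many colors as the best such choice.

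\paragraph{Algorithm 3.} Let $\pi=\min\{1,\sigma/|W|\}$ and $U_1=U$. For $i=1,\dots,L$, as long as $U_i\neq\emptyset$, do the following.
\begin{enumerate}
\item Let $\pi_i=\min\{1,\sigma/|U_i|\}$, and let $E_i$ be the set of remaining edges between $U_i$ and $W$.
\item List three random candidates: a completed sample of $W$, a completed sample of $U_i$, and the union of independent samples of $U_i$ and $W$.
\item Call an edge $uw\in E_i$ of color $c$, with $u\in U_i$, \emph{heavy at $u$} if $u$ has at least $1/\pi$ edges of color $c$ in $E_i$. Call it \emph{heavy at $w$} if $w$ has at least $1/\pi_i$ edges of color $c$ in $E_i$. Delete all heavy edges.
\item Let $m_c$ be the number of edges of color $c$ left in $E_i$. For each color with $\pi\pi_im_c\ge1$, delete these edges.
\item Let $U_{i+1}$ consist of the vertices of $U_i$ whose degree is still greater than $16t/\pi$.
\end{enumerate}

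Every candidate has at most $2\sigma$ vertices, and the deletions do not depend on the random choices. Say that the run \emph{succeeds} if one of its candidates spans at least $2t\sigma$ colors in expectation. There are at most $n^2$ colors, so such a candidate spans at least $t\sigma$ colors with probability at least $1/n^2$. We draw each candidate $n^3$ times, and so a successful run lists a set spanning $t\sigma$ colors with high probability.

\begin{lemma}\label{lem:thin}
If the run does not succeed, then at its end:
\begin{enumerate}
\item[(a)] every vertex of $U$ has degree at most $16t|W|/\sigma$;
\item[(b)] every rainbow edge set $F$ that touches at most $\sigma$ vertices on each side has lost at most $24Lt\sigma$ edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a round $i$. Suppose that $z$ edges of $F\cap E_i$ are heavy at their endpoint in $U_i$. For each of them, with probability at least $1-1/e>1/2$, the sample of $W$ contains a vertex joined to that endpoint by an edge of the same color. These colors are distinct, and the endpoints number at most $\sigma$. The first candidate therefore spans at least $z/4$ colors in expectation, so $z<8t\sigma$. The second candidate gives the same bound for edges that are heavy at their endpoint in $W$.

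Next fix a color $c$ with $m_c>0$. Let $X$ count those of its $m_c$ edges that lie inside the third candidate, and let $\mu=\E X=\pi\pi_im_c$. None of these edges is heavy. So each shares its endpoint in $U_i$ with fewer than $1/\pi$ of them, and its endpoint in $W$ with fewer than $1/\pi_i$. Two distinct vertices of $W$ are both sampled with probability at most $\pi^2$, and two of $U_i$ with probability at most $\pi_i^2$. Hence $\E X^2\le\mu(3+\mu)$, and
\[
\Pr[X>0]\ge\frac{\mu^2}{\E X^2}\ge\frac{\min\{1,\mu\}}{4}.
\]
Since the run does not succeed, it follows that
\begin{equation}\label{eq:colors}
\sum_c\min\{1,\pi\pi_im_c\}<8t\sigma.
\end{equation}
So Step~4 affects fewer than $8t\sigma$ colors, and each has at most one edge in $F$. In total $F$ loses at most $24t\sigma$ edges in this round, which proves (b).

If $|W|\le\sigma$, then $\pi=1$ and every edge is deleted as heavy in the first round, so (a) holds. Otherwise $16t/\pi=16t|W|/\sigma$, and it suffices to show that the sets $U_i$ become empty. By~\eqref{eq:colors}, fewer than $8t\sigma/(\pi\pi_i)$ edges of $E_i$ survive round $i$. If $|U_i|>\sigma$, this gives $|U_{i+1}|<\sigma/(2\pi_i)=|U_i|/2$. If $|U_i|\le\sigma$, then $\pi_i=1$, every edge of $E_i$ is heavy, and $U_{i+1}=\emptyset$. Thus $L$ rounds are enough.
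\end{proof}

\subsection{An $\tO(n^{1/5})$-approximation}

\begin{lemma}\label{lem:rainbow}
Let $G$ be a colored simple bipartite graph with at most $n$ vertices on each side. Suppose we are given $j$ and $k\ge1$ such that $G$ has a rainbow subgraph with $k$ edges and at most $j$ vertices. Then with high probability we can find a vertex set $S$ that spans $x\ge1$ colors and satisfies
\[
|S|=O(n^{1/5}L)\cdot\frac jk\cdot\min\{x,k\}.
\]
\end{lemma}

Set
\[
\gamma=\lceil n^{1/5}\rceil,\qquad d=k/j,\qquad\delta=\lceil d/2\rceil,\qquad t=\frac{d}{96L\gamma}.
\]
If $t<1$, the two endpoints of any edge satisfy the lemma. We assume $t\ge1$, and so
\begin{equation}\label{eq:delta}
\delta\ge48Lt\gamma>\gamma.
\end{equation}

\paragraph{Algorithm 4.} All calls to Algorithm~3 use this value of $t$.
\begin{enumerate}
\item Run Algorithm~3 on $G$ with $\sigma=\gamma j$. Run it again on the resulting graph, with the same $\sigma$ and the two sides exchanged. Let $G'$ be the graph that remains.
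\item For each non-isolated vertex $v$ of $G'$, let $W_1=\Gamma_{G'}(v)$ and $W_2=\Gamma_{G'}(W_1)$. For $s=1,2$, run Algorithm~3 with $W=W_s$ and $\sigma=\gamma^s\delta$, on a fresh copy of the subgraph of $G'$ between $W_s$ and the opposite side.
\item Among all listed candidates that span $x\ge1$ colors, return one that minimizes its size divided by $\min\{x,k\}$.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:rainbow}]
A successful run with $\sigma\le\gamma j$ lists, with high probability, a set of at most $2\sigma$ vertices that spans $x\ge t\sigma$ colors. Its size divided by $\min\{x,k\}$ is at most
\[
\max\{2/t,\;2\gamma j/k\}=192L\gamma\cdot j/k,
\]
as required. We assume that no run with $\sigma\le\gamma j$ succeeds, and derive a contradiction.

By Lemma~\ref{lem:thin}(a), every degree in $G'$ is at most $16tn/(\gamma j)$. This is at most the number $\Delta$ defined by
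\begin{equation}\label{eq:n}
n=\frac{\gamma^2j\Delta}{\delta}.
\end{equation}
By Lemma~\ref{lem:thin}(b), each run in Step~1 removes at most $24Lt\gamma j=k/4$ edges of the hidden rainbow subgraph. So at least $k/2$ of its edges lie in $G'$. From these, repeatedly delete vertices of degree less than $d/2$. This removes fewer than $k/2$ edges. What is left is a nonempty rainbow subgraph $H$ of $G'$, with at most $j$ vertices and minimum degree at least $\delta$. In particular $\delta\le j$ and $\delta\le\Delta$.

\emph{Claim.} Consider a run in Step~2 on a set $W$. Let $Y\subseteq W\cap V(H)$, and suppose that this run has $\sigma=\gamma|Y|$. Then
\begin{equation}\label{eq:growth}
|\Gamma_H(Y)|\ge\min\Bigl\{\gamma|Y|,\ \frac{\gamma^2|Y|^2}{|W|}\Bigr\}.
\end{equation}

To prove the claim, note that $\sigma\le\gamma j$, so the run does not succeed. Suppose that $|\Gamma_H(Y)|<\gamma|Y|$. The edges of $H$ at $Y$ form a rainbow set of size at least $\delta|Y|$, which touches at most $\sigma$ vertices on each side. By Lemma~\ref{lem:thin}(b) and~\eqref{eq:delta}, the run deletes at most $24Lt\gamma|Y|\le\delta|Y|/2$ of them. Counting the surviving edges from $\Gamma_H(Y)$ with Lemma~\ref{lem:thin}(a), we get
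\[
\frac{\delta|Y|}{2}\le|\Gamma_H(Y)|\cdot\frac{16t|W|}{\gamma|Y|}.
\]
Since $\delta\ge32t\gamma$, this proves~\eqref{eq:growth}.

Now fix a vertex $v$ of $H$, and let $Y_1$ consist of $\delta$ of its neighbors in $H$. Then $Y_1\subseteq W_1$ and $|W_1|\le\Delta$, so the claim gives
\[
j\ge|\Gamma_H(Y_1)|\ge\min\{\gamma\delta,\ \gamma^2\delta^2/\Delta\}.
\]
If $\Delta\ge\gamma\delta$, the minimum is the second term, and~\eqref{eq:n} gives $n\ge\gamma^4\delta>\gamma^5$. This is impossible. Therefore $\Delta<\gamma\delta$ and $|\Gamma_H(Y_1)|\ge\gamma\delta$.

Choose $Y_2\subseteq\Gamma_H(Y_1)$ of size $\gamma\delta$. Then $Y_2\subseteq W_2$ and $|W_2|\le\Delta^2$, so the claim gives
\[
j\ge|\Gamma_H(Y_2)|\ge\min\{\gamma^2\delta,\ \gamma^4\delta^2/\Delta^2\}.
\]
Substituting in~\eqref{eq:n}, and using $\gamma<\delta\le\Delta<\gamma\delta$, we obtain
\[
n\ge\min\{\gamma^4\Delta,\ \gamma^6\delta/\Delta\}>\gamma^5.
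\]
This contradicts the choice of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
Number the vertices and make a left and a right copy of each. Replace every edge $uv$ with $u<v$ by an edge of the same color from the left copy of $u$ to the right copy of $v$. A vertex set of this bipartite graph maps to a vertex set of the original graph that is no larger and spans at least the same colors.

Suppose that $r$ colors are still missing, and delete the edges whose colors are already spanned. The optimum induces $r$ remaining edges of distinct colors. In the bipartite graph they touch $j\le2\,\OPT$ vertices. Guess $j$ and apply Lemma~\ref{lem:rainbow} with $k=r$. This meets the hypothesis of Lemma~\ref{lem:greedy} with $\rho=O(n^{1/5}L)$. Since $p\le n^2$, the final ratio is $O(n^{1/5}\log^2n)$.
\end{proof}

\section{Open Problems}\label{sec:open}

The main question is whether either problem is really harder than S$p$ES. Under the conjecture of~\cite{CDK}, the right exponent lies in $[3-2\sqrt2,\,1/4]$ for Steiner $k$-Forest and in $[3-2\sqrt2,\,1/5]$ for Smallest $p$-Color Subgraph.

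For Steiner $k$-Forest, Lemma~\ref{lem:cheap} uses the tree only to optimize linear functions over cheap sets. An algorithm that also guesses internal nodes of the optimum might do better. Since the auxiliary graph has degree $d\approx g$, improving the ratio in that lemma from $(n/d)^{1/3}$ to $(n/d)^{1/4}$ would give $\tO(n^{1/5})$.

For the colored problem, inequality~\eqref{eq:growth} gives the full growth factor $\gamma$ only when the optimum occupies a $1/\gamma$ fraction of $W$. This restriction keeps us from using the longer walks that reach the exponent $3-2\sqrt2$ for S$p$ES. It would also be interesting to extend Lemma~\ref{lem:thin} to colored hypergraphs. There the problem is a form of Red-Blue Set Cover, whose best known ratio is $\tO(m^{1/3})$~\cite{CMV}, compared with $m^{1/4+\epsilon}$ for M$p$U.

\end{document}
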